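\documentclass[11pt]{amsart}
\usepackage{fullpage,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sp}{\mathbb S}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cX}{\mathcal X}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\vol}{vol}

\title{A Weyl law for the purely imaginary resonances of symmetric convex obstacles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Scattering resonances, decaying modes, Weyl law, complex Monge--Amp\`ere operator}
\subjclass[2020]{Primary 35P25, 35B34. Secondary 32U20}

\begin{document}

\begin{abstract}
We sharpen the two-sided bounds of Lax and Phillips to an asymptotic formula
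\[
N_{\cO}(\sigma)\sim C(\cO)\,\sigma^{d-1}
\]
for every smooth, centrally symmetric, convex obstacle $\cO$ in odd dimension $d\ge3$. Here $N_{\cO}(\sigma)$ counts the Dirichlet resonances $-is$ with $0<s<\sigma$. The constant is the Monge--Amp\`ere mass of an extremal function on the complex quadric. For convex obstacles without symmetry, we determine $N_\cO(\sigma)$ for large $\sigma$ up to a factor depending only on $d$.
\end{abstract}

\maketitle

\section{Introduction}

This article concerns the modes of the wave equation outside an obstacle that decay without oscillating. Let $d\ge3$ be odd. By an \emph{obstacle} we mean the closure $\cO$ of a bounded domain in $\R^d$ with $C^\infty$ boundary. We call it \emph{strictly star-shaped} if $(x-x_0)\cdot\nu(x)>0$ on $\partial\cO$ for some $x_0$, where $\nu$ is the outer normal. The Dirichlet resolvent $(-\Delta-\lambda^2)^{-1}$ on $\R^d\setminus\cO$ continues meromorphically from the upper half-plane to $\C$, and its poles are the resonances of $\cO$ (see \cite{DZ}). Our object is
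\[
N_\cO(\sigma)=\#\{0<s<\sigma\mid -is\text{ is a resonance of }\cO\},
\]
where each resonance is counted with the rank of its residue.

In 1969, Lax and Phillips \cite{LP} proved that $N_\cO(\sigma)$ has exact order $\sigma^{d-1}$ for star-shaped obstacles, by comparison with an inscribed and a circumscribed ball. Beale \cite{Be} treated further boundary conditions. These results leave open whether $\sigma^{1-d}N_\cO(\sigma)$ converges, and which geometric quantity the limit would be. As far as we know, convergence has been established only for the ball, where the resonances are zeros of Hankel functions. The Weyl law of Sj\"ostrand and Zworski \cite{SZ} for convex obstacles concerns a different region, namely bands close to the real axis.

We answer both questions for centrally symmetric convex obstacles. To describe the limit, put $n=d-1$ and
\[
Q=\{\zeta\in\C^d\mid\zeta_1^2+\dots+\zeta_d^2=1\},\qquad \Sp=Q\cap\R^d .
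\]
A \emph{symmetric body} is a compact convex set $K=-K$ in $\R^d$ with non-empty interior. For such $K$, let
\[
\phi_K(\zeta)=\max_{x\in K}\ x\cdot\re\zeta .
\]
Consider the plurisubharmonic functions $v$ on $Q$ with
\[
v\le\phi_K\ \text{ on }Q,\qquad v\le0\ \text{ on }\Sp,\qquad \limsup_{\zeta\to\infty}\frac{v(\zeta)}{\log|\zeta|}<\infty ,
\]
and let $U_K$ be the upper semicontinuous regularisation of their supremum. With $dd^c=\frac i\pi\partial\bar\partial$, define
\begin{equation}\label{defC}
C(K)=\frac1{2\,n!}\int_{\Sp}(dd^cU_K)^n .
\end{equation}
Since $U_{cK}=cU_K$, we have $C(cK)=c^nC(K)$ for $c>0$.

\begin{theorem}\label{main}
For every convex obstacle with $\cO=-\cO$, we have $0<C(\cO)<\infty$ and
\[
N_\cO(\sigma)=\big(C(\cO)+o(1)\big)\sigma^{d-1}\qquad(\sigma\to\infty).
\]
\end{theorem}

No curvature or analyticity condition is imposed on the boundary. For the ball $B_R$ of radius $R$, we check in Section \ref{last} that
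\begin{equation}\label{ball}
C(B_R)=\frac1{n!}\Big(\frac R{\gamma_0}\Big)^n,\qquad \gamma_0=\max_{t>0}\frac t{\cosh t}=0.66274\ldots,
\end{equation}
which is the constant of \cite{LP}. Table \ref{tab} compares the values available in
\begin{equation}\label{shape}
C_-\le\liminf_{\sigma\to\infty}\frac{N_\cO(\sigma)}{\sigma^{d-1}}\le\limsup_{\sigma\to\infty}\frac{N_\cO(\sigma)}{\sigma^{d-1}}\le C_+ .
\end{equation}

\begin{table}[htbp]
\centering
\def\arraystretch{1.25}
\begin{tabular}{|c||c|c|c|}
\hline
 & Obstacle & $C_-$ & $C_+$\\ \hline
Lax--Phillips \cite{LP} (1969) & star-shaped, $B_r\subset\cO\subset B_R$ & $(r/\gamma_0)^n/n!$ & $(R/\gamma_0)^n/n!$\\ \hline
Theorem \ref{general} & strictly star-shaped, $K_1\subset\cO\subset K_2$ & $C(K_1)$ & $C(K_2)$\\ \hline
Theorem \ref{main} & symmetric and convex & $C(\cO)$ & $C(\cO)$\\ \hline
\end{tabular}
\medskip
\caption{Constants in \eqref{shape}}\label{tab}
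\end{table}

Theorem \ref{main} is a special case of the next statement, in which arbitrary symmetric bodies replace the two balls.

\begin{theorem}\label{general}
Let $K_1$ and $K_2$ be symmetric bodies. Let $\cO$ be a strictly star-shaped obstacle that contains a translate of $K_1$ and lies in a translate of $K_2$. Then \eqref{shape} holds with $C_-=C(K_1)$ and $C_+=C(K_2)$.
\end{theorem}

\begin{remark}
The proof of Theorem \ref{general} has three ingredients.

\noindent(i) We express $N_\cO(\sigma)$ as the negative index of a Hermitian form, and this index increases with the obstacle. In substance this step is due to Lax and Phillips, who worked with the scattering matrix. We give a short proof with layer potentials.

\noindent(ii) We compare sources supported in $K$ with polynomials bounded by $e^{\sigma\phi_K}$ on $Q$. This is a statement of Paley--Wiener type, uniform in $\sigma$. For related results at a fixed real frequency, see \cite{KS}.

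\noindent(iii) We count the polynomials whose size on $\Sp$ exceeds their weighted norm, using the volume asymptotics of Berman and Boucksom \cite{BB}. Reading off such a count from the maximum of two norms is a device of Chen and Maclean \cite{CM}. The answer \eqref{defC} parallels the solution of Kolmogorov's problem on widths by Zakharyuta and Nivoche (see \cite{Ni}).
\end{remark}

Our second theorem gives the size of $C(K)$. If the ellipsoid of maximal volume in a convex body $K$ has semi-axes $\ell_1\ge\dots\ge\ell_d$, set
\[
D(K)=\ell_1^{\,d-1}\prod_{j=2}^{d-1}\frac1{1+\log(\ell_1/\ell_j)} .
\]

\begin{theorem}\label{size}
There is $c>0$, depending only on $d$, such that $cD(K)\le C(K)\le c^{-1}D(K)$ for every symmetric body $K$.
\end{theorem}

Together, the last two theorems cover convex obstacles that have no symmetry.

\begin{corollary}\label{cor}
There is $c>0$, depending only on $d$, such that every convex obstacle satisfies \eqref{shape} with $C_-=cD(\cO)$ and $C_+=c^{-1}D(\cO)$.
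\end{corollary}

The two bounds in the first row of Table \ref{tab} differ by a factor of order $(\ell_1/\ell_d)^{d-1}$, which can be arbitrarily large. The corollary also shows that the count is not governed by the area of the boundary, although it has the order of a surface term. A needle in $\R^3$ of length $1$ and thickness $\delta$ has area of order $\delta$, whereas $D$ has order $1/\log(1/\delta)$.

\begin{remark}
We do not prove convergence for obstacles that are non-convex or non-symmetric. Convexity is used in (ii), and symmetry is used to split the form in (i) according to parity. We also make no claim about an asymptotic formula for the number of all resonances in a disc.
\end{remark}

\section{Preliminaries}

The dot product on $\C^d$ is bilinear. Implied constants may depend on the bodies and on fixed auxiliary parameters. They never depend on $\sigma$, on the degree $m$, or on the function being estimated.

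For $\re z>0$, let $G_z$ be the convolution kernel of $(-\Delta+z^2)^{-1}$ on $\R^d$. As $d$ is odd, it extends to an entire function of $z$. Put
\[
b=\frac1{2(2\pi)^{d-1}},\qquad\varepsilon=(-1)^{(d-1)/2}.
\]
Stone's formula for the free Laplacian \cite[\S3.1]{DZ} gives
\begin{equation}\label{stone}
G_{-z}(x)=G_z(x)-\varepsilon b\,z^{d-2}\int_\Sp e^{z\omega\cdot x}\,d\omega .
\end{equation}
Let $\omega\in\Sp$ and $\sigma>0$. Taking the Fourier transform along $\omega^\perp$, we find that for $x\cdot\omega>0$,
\begin{equation}\label{weyl}
G_\sigma(x)=b\,\sigma^{d-2}\int_{\omega^\perp}e^{-\sigma\zeta\cdot x}\,\frac{d\xi}{\langle\xi\rangle},\qquad \zeta=\langle\xi\rangle\omega+i\xi\in Q,\quad\langle\xi\rangle=\sqrt{1+|\xi|^2}.
\end{equation}

For a density $f$ on $\partial\cO$, let $L(z)f$ be the restriction to $\partial\cO$ of the single layer potential $G_z*(f\,dS)$. We use the following standard facts (see \cite[Chapters 7 and 9]{Ta}). The operators $L(z):H^{-1/2}(\partial\cO)\to H^{1/2}(\partial\cO)$ are elliptic, entire in $z$, and symmetric for real $z$. The operator $L(0)$ is coercive, and $L(z)-L(0)$ is compact. For smooth $f$, the outer minus the inner normal derivative of the potential is $-f$. Finally, the principal value of $\int\nabla G_z(x-y)f(y)\,dS(y)$ at $x\in\partial\cO$ is the mean of the two one-sided gradients.

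\subsection{Pluripotential theory on the quadric}
Each $\zeta\in Q$ has the form $\omega\cosh g+i\omega'\sinh g$, with $\omega,\omega'$ orthonormal in $\R^d$ and a unique $g=g(\zeta)\ge0$. Thus $\Sp=\{g=0\}$ and $|\zeta|\le\sqrt2\cosh g$. If a symmetric body $K$ has inradius $r$ and circumradius $R$, then
\begin{equation}\label{phi}
r\cosh g\le\phi_K\le R\cosh g .
\end{equation}

\begin{lemma}[Three circles]\label{three}
Let $v$ be plurisubharmonic on $Q$, with $v\le0$ on $\Sp$. If $v\le M$ on $\{g=T\}$ for some $T>0$, then $v\le Mg/T$ on $\{g\le T\}$. In particular, if $v-ag$ is bounded above, then $v\le ag$.
\end{lemma}

\begin{proof}
The curves $w\mapsto\frac12(w+w^{-1})\omega+\frac i2(w-w^{-1})\omega'$, $|w|\ge1$, cover $Q$, and $g=\log|w|$ on them. Apply the maximum principle on the annulus $1\le|w|\le e^T$. For the last assertion, let $T\to\infty$.
\end{proof}

Let $\cH_m$ be the space of homogeneous polynomials of degree $m$ on $\C^d$. Its dimension $d_m$ is asymptotic to $m^n/n!$. On $Q$, it coincides with the space of polynomials of degree at most $m$ and parity $(-1)^m$. Write $\|h\|_\Sp=\max_\Sp|h|$. Lemma \ref{three} gives
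\begin{equation}\label{BW}
\sup_Q|h|e^{-mg}=\|h\|_\Sp\qquad(h\in\cH_m).
\end{equation}
The case $m=1$ shows that $g(\zeta)=\max\log|\zeta\cdot(\omega-i\omega')|$, with the maximum taken over orthonormal pairs. Hence $g$ is the restriction to $Q$ of a continuous, logarithmically homogeneous, plurisubharmonic function on $\C^d\setminus\{0\}$. Also, the reproducing kernel of $\cH_m$ in $L^2(\Sp)$ is constant on the diagonal, so
\begin{equation}\label{L2}
\|h\|_\Sp\ll d_m^{1/2}\|h\|_{L^2(\Sp)}\qquad(h\in\cH_m).
\end{equation}

\begin{lemma}[Bedford--Taylor \cite{BT}]\label{BT}
Let $v$ be a locally bounded plurisubharmonic function on $Q$.

\noindent{\rm(a)} If $B$ is a relatively compact coordinate ball, there is a plurisubharmonic $\tilde v\ge v$, equal to $v$ outside $B$, with $(dd^c\tilde v)^n=0$ in $B$.

\noindent{\rm(b)} If locally bounded plurisubharmonic functions $v_j$ increase to $v$ almost everywhere, then $(dd^cv_j)^n\to(dd^cv)^n$ weakly.
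\end{lemma}

For a continuous function $\psi$ on $Q$, let $P\psi$ be its largest plurisubharmonic minorant.

\begin{lemma}[Berman--Boucksom \cite{BB}]\label{BB}
Let $a>0$. Let $\psi,\psi'$ be even continuous functions on $Q$, each differing from $ag$ by a constant outside a compact set. Put $\mathcal B_m(\psi)=\{h\in\cH_m\mid |h|\le e^{m\psi/a}\text{ on }Q\}$. Then the following limit exists and satisfies
\[
\lim_{m\to\infty}\frac1{2(m/a)^d}\log\frac{\vol\mathcal B_m(\psi)}{\vol\mathcal B_m(\psi')}\le\frac1{2\,n!}\int_Q(P\psi-P\psi')\,(dd^cP\psi')^n .
\]
\end{lemma}

\begin{proof}
The quotient $Q/\{\pm1\}$ is the complement of a hypersurface in $\mathbb P^n$. The functions $\psi/a$ and $\psi'/a$ extend to continuous weights on the hyperplane bundle, and $\cH_m$ is the space of sections of its $m$-th power. The plurisubharmonic envelopes $\Psi,\Psi'$ of these weights are bounded weights, and they correspond to $P\psi/a$ and $P\psi'/a$. By \cite[Theorem A]{BB},
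\[
\lim_{m\to\infty}\frac1{2md_m}\log\frac{\vol\mathcal B_m(\psi)}{\vol\mathcal B_m(\psi')}=\frac1{n+1}\sum_{j=0}^n\int_{\mathbb P^n}(\Psi-\Psi')(dd^c\Psi)^j\wedge(dd^c\Psi')^{n-j}.
\]
Integration by parts shows that the integrals do not increase with $j$. So the right-hand side is at most the integral with $j=0$. The Monge--Amp\`ere measure of a bounded weight does not charge hypersurfaces, so this integral is $\frac12a^{-d}\int_Q(P\psi-P\psi')(dd^cP\psi')^n$. Finally, $md_m\sim m^d/n!$.
\end{proof}

\subsection{Polynomial approximation of the exponential}

\begin{lemma}\label{exp}
For each $\delta>0$ there are $\theta\in(0,1)$ and polynomials $\pi_m$ of degree at most $m$ such that
\[
|e^w-\pi_m(w)|+|e^w-\pi_m'(w)|\ll\theta^me^{|\re w|+\delta|w|}\qquad(w\in\C).
\]
\end{lemma}

\begin{proof}
Let $\Omega$ be the open $\delta$-neighbourhood of $[0,1]$ in $\C$. The set $\{1/p\mid p\notin\Omega\}\cup\{0\}$ is compact, has connected complement, and omits $1$. By the Bernstein--Walsh theorem \cite[\S6.3]{Ra}, on this set $1/(1-z)$ is approximated within $O(\theta^m)$ by a polynomial $\varrho_m$ of degree at most $m$. Take
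\[
\pi_m(w)=\frac1{2\pi i}\int_{\partial\Omega}e^{pw}\varrho_m(1/p)\,\frac{dp}p .
\]
With $1/(1-z)$ in place of $\varrho_m(z)$, the same integral equals $e^w$. Since $|e^{pw}|\le e^{|\re w|+\delta|w|}$ on $\partial\Omega$, both estimates follow.
\end{proof}

\section{Proof of Theorem \ref{general}}

For a compact set $K\subset\R^d$, let $H^{-1}_K$ consist of the elements of $H^{-1}(\R^d)$ supported in $K$. For $f\in H^{-1}_K$ and $\sigma>0$, write
\[
\|f\|_\sigma^2=\langle G_\sigma*f,\bar f\rangle,\qquad \hat f(\zeta)=\langle f,e^{\sigma\zeta\cdot x}\rangle ,
\]
where the brackets denote the bilinear pairing. The norm $\|\cdot\|_\sigma$ is dual to $(\|\nabla w\|_{L^2}^2+\sigma^2\|w\|_{L^2}^2)^{1/2}$. In particular, $\|f\|_\sigma\le\|f\|_{L^2}$ for $\sigma\ge1$. Consider the Hermitian form
\[
q_\sigma(f)=\|f\|_\sigma^2-\varepsilon b\,\sigma^{d-2}\int_\Sp\hat f(-\omega)\overline{\hat f(\omega)}\,d\omega ,
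\]
and let $I(K,\sigma)$ be the largest dimension of a subspace of $H^{-1}_K$ on which it is negative definite. This number increases with $K$. It is invariant under translations, because translating $f$ by $x_0$ multiplies $\hat f(\pm\omega)$ by $e^{\pm\sigma\omega\cdot x_0}$.

\subsection{Resonances and the index}

\begin{proposition}\label{index}
If $\cO$ is a strictly star-shaped obstacle, then $N_\cO(\sigma)=I(\cO,\sigma)$ for all $\sigma>0$.
\end{proposition}

\begin{proof}
We may assume that $x\cdot\nu>0$ on $\partial\cO$. Let $s>0$ and $0\ne f\in\ker L(-s)$. By ellipticity, $f$ is smooth. The potential $u=G_{-s}*(f\,dS)$ solves $(-\Delta+s^2)u=0$ off $\partial\cO$ and vanishes on $\partial\cO$. It therefore vanishes in $\cO$, and its outer gradient on $\partial\cO$ is $-f\nu$. Consequently,
\[
\mathrm{p.v.}\int_{\partial\cO}\nabla G_{-s}(x-y)f(y)\,dS(y)=-\tfrac12f(x)\nu(x).
\]
The scaling $G_{-s}(x)=s^{d-2}G_{-1}(sx)$ gives $s\partial_sG_{-s}=x\cdot\nabla G_{-s}+(d-2)G_{-s}$. Since $L(-s)f=0$ and $\nabla G_{-s}$ is real and odd,
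\begin{align*}
\big\langle s\,(\partial_s[L(-s)])f,\bar f\big\rangle&=\iint(x-y)\cdot\nabla G_{-s}(x-y)\,f(y)\overline{f(x)}\,dS(y)\,dS(x)\\
&=2\re\int\overline{f(x)}\;x\cdot\Big(\mathrm{p.v.}\int\nabla G_{-s}(x-y)f(y)\,dS(y)\Big)dS(x)\\
&=-\int_{\partial\cO}(x\cdot\nu)|f|^2\,dS<0 .
\end{align*}

In the inner product defined by $L(0)$, the operators $L(0)^{-1}L(-s)$ form an analytic self-adjoint family of compact perturbations of the identity. The last inequality says that their eigenvalues can cross zero only downwards, and with non-zero speed. Hence the negative index of $L(-\sigma)$ is
\begin{equation}\label{flow}
\sum_{0<s<\sigma}\dim\ker L(-s).
\end{equation}
Moreover, at each $z=-s$ with a non-trivial kernel, $L(z)^{-1}$ has a simple pole. Its residue is $\sum_j\langle\cdot,f_j\rangle f_j$ for a real basis $(f_j)$ of the kernel.

For $\re z>0$, the exterior Dirichlet resolvent at $\lambda=iz$ is
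\[
w\longmapsto G_z*w-G_z*\Big(L(z)^{-1}\big[(G_z*w)|_{\partial\cO}\big]\,dS\Big),
\]
and this formula provides its continuation. The residue at $z=-s$ is $-\sum_j\langle\cdot,u_j\rangle u_j$, where $u_j$ is the potential of $f_j$. The $u_j$ are linearly independent outside $\cO$, since $\partial_\nu u_j=-f_j$. Thus \eqref{flow} equals $N_\cO(\sigma)$.

By \eqref{stone}, $\langle L(-\sigma)f,\bar f\rangle=q_\sigma(f\,dS)$. The distributions $f\,dS$ with $f\in H^{-1/2}(\partial\cO)$ make up $H^{-1}_{\partial\cO}$. It remains to pass from $\partial\cO$ to $\cO$. With respect to $\|\cdot\|_\sigma$, there is an orthogonal decomposition
\[
H^{-1}_\cO=H^{-1}_{\partial\cO}\oplus(-\Delta+\sigma^2)H^1_0(\operatorname{int}\cO),
\]
where functions in $H^1_0$ are extended by zero. Indeed, orthogonality to the second summand means vanishing in the interior. On that summand $\hat f=0$ on $\Sp$. It is therefore $q_\sigma$-positive and $q_\sigma$-orthogonal to the first, and does not change the index.
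\end{proof}

For the rest of this section, $K$ is a symmetric body with inradius $r$ and circumradius $R$. Put
\[
\cX_K=\{f\in H^{-1}_K\mid f(-x)=\varepsilon f(x)\}.
\]
Even and odd distributions are $q_\sigma$-orthogonal, and $q_\sigma$ is positive on those of parity $-\varepsilon$. Hence $I(K,\sigma)$ is the largest dimension of a subspace of $\cX_K$ whose non-zero elements satisfy
\begin{equation}\label{neg}
\|f\|_\sigma^2<b\,\sigma^{d-2}\|\hat f\|_{L^2(\Sp)}^2 .
\end{equation}

\subsection{The extremal functions}
For $a>0$, set
\[
U_a=P\big(\min(\phi_K,ag)\big),\qquad C_a(K)=\frac1{2\,n!}\int_\Sp(dd^cU_a)^n .
\]
We have $0\le U_a\le ag$, so $U_a$ vanishes on $\Sp$.

\begin{lemma}\label{env}
The measure $(dd^cU_a)^n$ is carried by $\Sp\cup\{U_a=\phi_K\}$. Furthermore, $C_a(K)\to C(K)$ as $a\to\infty$.
\end{lemma}

\begin{proof}
Take a point outside $\Sp$ at which $U_a<\phi_K$. By upper semicontinuity, it is the centre of a coordinate ball $B'$, disjoint from $\Sp$, with $\sup_{B'}U_a<\inf_{B'}\phi_K$. Apply Lemma \ref{BT}(a) to $U_a$ in a smaller concentric ball. The resulting function is at most $\phi_K$ by the maximum principle, and at most $ag$ by Lemma \ref{three}. So it equals $U_a$, which proves the first assertion.

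By Lemma \ref{three}, every function in the definition of $U_K$ is at most $U_a$ for some $a$. Conversely, each $U_a$ is such a function. Hence $U_a$ increases to $U_K$ almost everywhere. Lemma \ref{three} with $T=1$ and \eqref{phi} give $U_a\le2Rg$ on $\{g\le1\}$. Thus $U_a<r\le\phi_K$ on the fixed neighbourhood $\{g<r/2R\}$ of $\Sp$. In this neighbourhood all the measures $(dd^cU_a)^n$ are carried by the compact set $\Sp$. The second assertion now follows from Lemma \ref{BT}(b).
\end{proof}

\subsection{Counting polynomials}
For $s>0$, write $\|h\|_{K,s}=\sup_Q|h|e^{-s\phi_K}$. This norm decreases as $s$ increases.

\begin{proposition}\label{count}
Fix $a,t>0$, put $s=m/a$, and let $m\to\infty$.

\noindent{\rm(a)} Every subspace of $\cH_m$ on which $\|h\|_\Sp\ge e^{st}\|h\|_{K,s}$ has dimension at most $(C_a(K)+o(1))s^n$.

\noindent{\rm(b)} Some subspace of $\cH_m$ on which $\|h\|_\Sp\ge e^{-st}\|h\|_{K,s}$ has dimension at least $(C_a(K)-o(1))s^n$.
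\end{proposition}

\begin{proof}
By John's theorem \cite{Jo}, there are Hermitian norms $|\cdot|_K$ and $|\cdot|_\Sp$ on $\cH_m$ that are within a factor $d_m$ of $\|\cdot\|_{K,s}$ and $\|\cdot\|_\Sp$. Choose a basis $(h_j)$ that is orthonormal for the first and orthogonal for the second. Define $t_j$ by $|h_j|_\Sp=e^{st_j}$.

For $\tau\in\R$, let $\psi_\tau=\min(\phi_K,\tau+ag)$. By \eqref{phi}, this function satisfies the hypotheses of Lemma \ref{BB}. By \eqref{BW}, $\mathcal B_m(\psi_\tau)$ is the unit ball of the norm
\[
\max\big(\|h\|_{K,s},\,e^{-s\tau}\|h\|_\Sp\big).
\]
Up to dilation by a factor $2d_m$, this ball is the ellipsoid with complex semi-axes $\min(1,e^{s(\tau-t_j)})$ in the basis $(h_j)$. Therefore
\[
\frac12\log\frac{\vol\mathcal B_m(\psi_\tau)}{\vol\mathcal B_m(\psi_0)}=s\sum_j\big(\min(\tau,t_j)-\min(0,t_j)\big)+O(d_m\log d_m).
\]
Now $P\psi_0=U_a$. The difference $P\psi_\tau-U_a$ is at most $\tau$ on $\Sp$, and at most $0$ on $\{U_a=\phi_K\}$. Lemmas \ref{BB} and \ref{env} yield, for either sign of $\tau$,
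\begin{equation}\label{key}
\lim_{m\to\infty}s^{-n}\sum_j\big(\min(\tau,t_j)-\min(0,t_j)\big)\le\tau\,C_a(K).
\end{equation}
For $\tau=t/2$, the sum is at least $\frac t2\#\{j\mid t_j\ge t/2\}$. For $\tau=-t/2$, it is at least $-\frac t2\#\{j\mid t_j>-t/2\}$. Hence
\[
\#\{j\mid t_j\ge t/2\}\le(C_a(K)+o(1))s^n,\qquad\#\{j\mid t_j>-t/2\}\ge(C_a(K)-o(1))s^n .
\]
For large $m$ we have $d_m^2<e^{st/2}$. The first inequality and the min-max principle then give (a). For (b), take the span of the $h_j$ with $t_j>-t/2$.
\end{proof}

\subsection{A lower bound for $I(K,\sigma)$}
Fix $a,\eta>0$. Let $m$ be the largest integer with $m\le a\sigma$ and $(-1)^m=\varepsilon$. For $h\in\cH_m$, put $u=h(-\partial/\sigma)G_\sigma$, so that
\[
(-\Delta+\sigma^2)u=h(-\partial/\sigma)\delta_0 .
\]
If $x\notin(1+\eta)K$, convexity provides $\omega\in\Sp$ with $x\cdot\omega\ge\phi_K(\omega)+\eta r$. By \eqref{weyl},
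\[
u(x)=b\,\sigma^{d-2}\int_{\omega^\perp}h(\zeta)e^{-\sigma\zeta\cdot x}\frac{d\xi}{\langle\xi\rangle},
\]
and on this contour $\phi_K(\zeta)=\langle\xi\rangle\phi_K(\omega)$. It follows that
\[
|u(x)|+|\nabla u(x)|\ll\sigma^{d-1}\|h\|_{K,\sigma}\int_{\omega^\perp}e^{-\sigma\eta r\langle\xi\rangle}d\xi\ll e^{-\sigma\eta r/2}\|h\|_{K,\sigma}.
\]

Fix an even smooth function $\chi$ that vanishes near $(1+\eta)K$ and equals $1$ outside $(1+2\eta)K$. Define
\[
f_h=(-\Delta+\sigma^2)(\chi u)=-2\nabla\chi\cdot\nabla u-u\Delta\chi\in\cX_{(1+2\eta)K}.
\]
We can also write $f_h=h(-\partial/\sigma)\delta_0-(-\Delta+\sigma^2)((1-\chi)u)$. Here $(1-\chi)u$ is a compactly supported distribution, and $-\Delta+\sigma^2$ annihilates $e^{\sigma\zeta\cdot x}$ for $\zeta\in Q$. Thus
\[
\hat f_h=h\ \text{ on }Q,\qquad\|f_h\|_\sigma\ll e^{-\sigma\eta r/2}\|h\|_{K,\sigma}.
\]

Let $h$ range over the subspace in Proposition \ref{count}(b), with $t=\eta r/4$. Since $s=m/a\le\sigma$, we have $\|h\|_{K,\sigma}\le e^{\sigma t}\|h\|_\Sp$ there. By \eqref{L2}, when $\sigma$ is large, $f_h$ satisfies \eqref{neg} for all such $h\ne0$. As $s\sim\sigma$, we obtain
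\[
I((1+2\eta)K,\sigma)\ge(C_a(K)-o(1))\sigma^n .
\]
Let $a\to\infty$, replace $K$ by $K/(1+2\eta)$, and then let $\eta\to0$. The homogeneity of $C$ gives
\begin{equation}\label{lower}
\liminf_{\sigma\to\infty}\sigma^{-n}I(K,\sigma)\ge C(K).
\end{equation}

\subsection{An upper bound for $I(K,\sigma)$}
Fix $0<\eta\le1$, put $K'=(1+3\eta)K$, and apply Lemma \ref{exp} with $\delta=\eta r/3R$. Let $a$ be so large that $\theta^ae^{3R}\le e^{-2}$. Let $m$ be the least integer with $m\ge a\sigma$ and $(-1)^m=\varepsilon$. For $f\in\cX_K$, define
\[
h_f(\zeta)=\langle f,\pi_m(\sigma\zeta\cdot x)\rangle .
\]
This polynomial has degree at most $m$ and parity $\varepsilon$, so on $Q$ it is an element of $\cH_m$.

For $x\in(1+\eta)K$, $\zeta\in Q$ and $w=\sigma\zeta\cdot x$, \eqref{phi} gives
\[
|\re w|+\delta|w|\le\sigma(1+2\eta)\phi_K(\zeta).
\]
Insert in the pairings a fixed cut-off that equals $1$ near $K$ and is supported in $(1+\eta)K$. Duality and Lemma \ref{exp} then show that on $Q$,
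\begin{equation}\label{approx}
|\hat f(\zeta)|+\theta^{-m}|\hat f(\zeta)-h_f(\zeta)|\ll\sigma|\zeta|\,e^{\sigma(1+2\eta)\phi_K(\zeta)}\|f\|_\sigma .
\end{equation}
By \eqref{phi}, $\sigma|\zeta|e^{-\sigma\eta\phi_K(\zeta)}\ll e^{-\sigma\eta r/2}$ on $Q$. With $s=m/a\ge\sigma$, we deduce from \eqref{approx} and the choice of $a$ that
\[
\|h_f\|_{K',s}\ll e^{-\sigma\eta r/2}\|f\|_\sigma,\qquad\|\hat f-h_f\|_\Sp\ll e^{-\sigma}\|f\|_\sigma .
\]

Now let $f$ range over a subspace whose non-zero elements satisfy \eqref{neg}, and let $\sigma$ be large. Then $\|h_f\|_\Sp\gg\sigma^{-d}\|f\|_\sigma$. Hence $f\mapsto h_f$ is injective, and on its image $\|h\|_\Sp\ge e^{s\eta r/4}\|h\|_{K',s}$. Proposition \ref{count}(a), applied to $K'$, gives
\[
I(K,\sigma)\le(C_a(K')+o(1))\sigma^n .
\]
Letting $a\to\infty$ and then $\eta\to0$, we arrive at
\begin{equation}\label{upper}
\limsup_{\sigma\to\infty}\sigma^{-n}I(K,\sigma)\le C(K).
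\end{equation}

\subsection{Conclusion}
By \eqref{lower} and \eqref{upper}, every symmetric body satisfies
\begin{equation}\label{limit}
\lim_{\sigma\to\infty}\sigma^{-n}I(K,\sigma)=C(K).
\end{equation}
In particular, $C(K)$ increases with $K$. Under the hypotheses of Theorem \ref{general}, Proposition \ref{index} gives
\[
I(K_1,\sigma)\le N_\cO(\sigma)\le I(K_2,\sigma),
\]
and the theorem follows from \eqref{limit}.

\section{Proof of Theorem \ref{size}}

After a rotation and a dilation, we may assume that the ellipsoid $E$ of maximal volume in $K$ has its axes along the coordinate axes, and that $\ell_1=1$. Put
\[
\Pi=\prod_{j=1}^d[-\ell_j,\ell_j],\qquad w_j=1+\log(1/\ell_j),\qquad w=(w_1,\dots,w_d).
\]
Then $1=w_1\le\dots\le w_d$ and $D(K)=(w_1\cdots w_n)^{-1}$. By John's theorem, $d^{-1/2}\Pi\subset E\subset K\subset d\Pi$. Since $C$ is monotone and homogeneous, it suffices to estimate $C(\Pi)$. We do this through \eqref{limit}.

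\subsection{The upper bound}
For $f\in H^{-1}_\Pi$, we have
\[
\hat f(\omega)=\sum_\alpha\frac{\sigma^{|\alpha|}}{\alpha!}\langle f,x^\alpha\rangle\,\omega^\alpha .
\]
Using a cut-off supported in $\frac32\Pi$, we obtain, uniformly in $\alpha$,
\[
|\langle f,x^\alpha\rangle|\ll\sigma\|f\|_\sigma\prod_j(2\ell_j)^{\alpha_j}=\sigma\|f\|_\sigma(2e)^{|\alpha|}e^{-w\cdot\alpha}.
\]
On $\Sp$, the terms with $w\cdot\alpha>6d\sigma$ therefore contribute $O(\sigma e^{(2e-6)d\sigma}\|f\|_\sigma)$, which is exponentially small. So for large $\sigma$, truncating the series is injective on any subspace where \eqref{neg} holds.

The truncations lie in the span of the functions $\omega^\alpha$ on $\Sp$ with $w\cdot\alpha\le6d\sigma$. The substitution $\omega_d^2=1-\omega_1^2-\dots-\omega_n^2$ does not increase $w\cdot\alpha$, so the monomials with $\alpha_d\le1$ already span this space. Hence
\[
I(\Pi,\sigma)\le2\prod_{j=1}^n\Big(\frac{6d\sigma}{w_j}+1\Big),\qquad\text{and so}\qquad C(\Pi)\le2(6d)^nD(K).
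\]

\subsection{The lower bound}
Let $0<\kappa\le1/8$ be a constant to be chosen, and put $k_j=\lfloor\kappa\sigma/w_j\rfloor$. Let $\beta_j$ be the convolution of the uniform probability density on $[\ell_j/2,3\ell_j/4]$ with $k_j$ copies of the uniform probability density on $[0,\ell_j/4k_j]$. Then $\beta_j$ is supported in $[\ell_j/2,\ell_j]$, and
\[
\|\beta_j^{(k)}\|_{L^2}\ll(8k_j/\ell_j)^k\le(\sigma/\ell_j)^k\qquad(0\le k\le k_j).
\]
Write $\beta(x)=\prod_{j=1}^d\beta_j(x_j)$. Let $p$ be a polynomial in the first $n$ variables, of degree at most $k_j$ in the $j$-th. Denote by $|p|$ the sum of the moduli of its coefficients, and set
\[
f_0=p(-\partial/\sigma)\beta,\qquad f(x)=f_0(x)+\varepsilon f_0(-x).
\]
Then $f\in\cX_\Pi$. Since $\ell_j^{-k_j}\le e^{\kappa\sigma}$, we have
\[
\|f\|_\sigma\ll e^{n\kappa\sigma}|p|,\qquad\hat f(\omega)=p(\omega)\hat\beta(\omega)+\varepsilon\,p(-\omega)\hat\beta(-\omega).
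\]

Let $J=[\frac1{2\sqrt d},\frac1{\sqrt d}]$, and consider the part of $\Sp$ where $(\omega_1,\dots,\omega_n)\in J^n$ and $\omega_d>0$. There $\hat\beta(\omega)\ge e^{\sigma/(4\sqrt d)}$ and $0\le\hat\beta(-\omega)\le1$. Expanding $p$ in products of Legendre polynomials for $J$ shows that
\[
|p|\le A^{1+k_1+\dots+k_n}\|p\|_{L^2(J^n)}\le A^{1+n\kappa\sigma}\|p\|_{L^2(J^n)},
\]
with $A>1$ depending only on $d$. Consequently,
\[
\|\hat f\|_{L^2(\Sp)}\ge\big(e^{\sigma/(4\sqrt d)}A^{-1-n\kappa\sigma}-O(1)\big)|p| .
\]
Choose $\kappa$, depending only on $d$, so that $n\kappa(1+\log A)<1/(4\sqrt d)$. For large $\sigma$, \eqref{neg} then holds whenever $p\ne0$. Thus $I(\Pi,\sigma)\ge\prod_{j=1}^n(k_j+1)$, and $C(\Pi)\ge\kappa^nD(K)$. This proves Theorem \ref{size}.

\section{Proofs of Theorem \ref{main} and Corollary \ref{cor}}\label{last}

A convex obstacle is strictly star-shaped with respect to any interior point. Theorem \ref{main} is therefore the case $K_1=K_2=\cO$ of Theorem \ref{general}, and the constant is positive and finite by Theorem \ref{size}.

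For Corollary \ref{cor}, translate $\cO$ so that its ellipsoid $E$ of maximal volume is centred at the origin. John's theorem gives $E\subset\cO\subset dE$. By Theorem \ref{general}, \eqref{shape} holds with $C_-=C(E)$ and $C_+=d^nC(E)$. As $D(E)=D(\cO)$, the corollary follows from Theorem \ref{size}.

It remains to verify \eqref{ball}. For $K=B_R$ we have $\phi_K=R\cosh g\ge Rg/\gamma_0$, with equality at some value $g=t_0>0$. Hence $U_K\ge Rg/\gamma_0$, and Lemma \ref{three} with $T=t_0$ gives equality on $\{g<t_0\}$. The measure $(dd^cg)^n$ has total mass $2$ on $Q$, because $g$ defines a bounded weight on the hyperplane bundle of $\mathbb P^n$. It is carried by $\Sp$, by Lemma \ref{env} for the unit ball and $a=1$, in which case $U_a=g<\cosh g$. Formula \eqref{ball} now follows from \eqref{defC}.

\begin{thebibliography}{CM15}

\bibitem[Bea74]{Be} J.~T. Beale, \emph{Purely imaginary scattering frequencies for exterior domains}, Duke Math. J. \textbf{41} (1974), 607--637.

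\bibitem[BT82]{BT} E.~Bedford and B.~A. Taylor, \emph{A new capacity for plurisubharmonic functions}, Acta Math. \textbf{149} (1982), 1--40.

\bibitem[BB10]{BB} R.~Berman and S.~Boucksom, \emph{Growth of balls of holomorphic sections and energy at equilibrium}, Invent. Math. \textbf{181} (2010), 337--394.

\bibitem[CM15]{CM} H.~Chen and C.~Maclean, \emph{Distribution of logarithmic spectra of the equilibrium energy}, Manuscripta Math. \textbf{146} (2015), 365--394.

\bibitem[DZ19]{DZ} S.~Dyatlov and M.~Zworski, \emph{Mathematical theory of scattering resonances}, Grad. Stud. Math. \textbf{200}, Amer. Math. Soc., 2019.

\bibitem[Joh48]{Jo} F.~John, \emph{Extremum problems with inequalities as subsidiary conditions}, Studies and essays presented to R.~Courant, Interscience, 1948, 187--204.

\bibitem[KS03]{KS} S.~Kusiak and J.~Sylvester, \emph{The scattering support}, Comm. Pure Appl. Math. \textbf{56} (2003), 1525--1548.

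\bibitem[LP69]{LP} P.~D. Lax and R.~S. Phillips, \emph{Decaying modes for the wave equation in the exterior of an obstacle}, Comm. Pure Appl. Math. \textbf{22} (1969), 737--787.

\bibitem[Niv04]{Ni} S.~Nivoche, \emph{Proof of a conjecture of Zahariuta concerning a problem of Kolmogorov on the $\epsilon$-entropy}, Invent. Math. \textbf{158} (2004), 413--450.

\bibitem[Ran95]{Ra} T.~Ransford, \emph{Potential theory in the complex plane}, London Math. Soc. Student Texts \textbf{28}, Cambridge Univ. Press, 1995.

\bibitem[SZ99]{SZ} J.~Sj\"ostrand and M.~Zworski, \emph{Asymptotic distribution of resonances for convex obstacles}, Acta Math. \textbf{183} (1999), 191--253.

\bibitem[Tay11]{Ta} M.~E. Taylor, \emph{Partial differential equations II}, 2nd ed., Appl. Math. Sci. \textbf{116}, Springer, 2011.

\end{thebibliography}

\end{document}
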